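\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\theoremstyle{definition}
\newtheorem{deff}{Definition}[section]
\newtheorem{oss}[deff]{Remark}
\newtheorem{ex}[deff]{Example}
\theoremstyle{plain}
\newtheorem{teo}[deff]{Theorem}
\newtheorem{lem}[deff]{Lemma}
\newtheorem{prop}[deff]{Proposition}
\newtheorem{cor}[deff]{Corollary}

\title[The Wallach Set Beyond Hilbert Spaces]{The Wallach Set Beyond Hilbert Spaces: Invariant Subspaces of $L^p$ and Random Holomorphic Functions on Symmetric Domains}
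\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be an irreducible bounded symmetric domain of dimension $d$ and rank $r\geq 2$. The Wallach set consists of the weights $\lambda$ of the M\"obius-invariant Hilbert spaces of holomorphic functions on $D$. We show that the same set governs the invariant spaces which are isometric to subspaces of $L^p$, for $p$ not even, up to the line $p\lambda=2d/r$ of the Hardy spaces. It also governs all invariant random holomorphic functions (with a logarithmic moment if $r=2$) and, if $r\geq3$, the intensities of ergodic invariant random divisors with locally square-integrable volume. The main tool is a sharp theorem on automatic integrability.
\end{abstract}
\maketitle

\section{Introduction}

In~\cite{AF1}, Arazy and Fisher characterized the Dirichlet space of the unit disc by its M\"obius invariance. Much work has since gone into finding out which invariant spaces of holomorphic functions can exist. Let $D$ be an irreducible bounded symmetric domain of dimension $d$, rank $r$, and genus $\gamma$, and let $G$ be the identity component of its group of biholomorphisms. For $\lambda\in\R$, the group $G$ acts on $\Hol(D)$, up to unimodular constants, by
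\[
U_\lambda(g)f=(f\circ g^{-1})\,(Jg^{-1})^{\lambda/\gamma},
\]
where $J$ denotes the complex Jacobian. This action is isometric on some non-zero reproducing kernel Hilbert space exactly when $\lambda$ lies in the Wallach set
\[
\Wc=\{ja/2\colon j=0,\dots,r-1\}\cup(a(r-1)/2,+\infty),
\]
where $a$ is a positive integer attached to $D$ (cf.~\cite{VR,Wallach,FK}). The space, denoted by $\Ac_\lambda$, is then unique (cf.~\cite{AF2}). Building on~\cite{AF2,Arazy}, Calzi~\cite{Calzi} classified, under natural continuity assumptions, the semi-Hilbert spaces on which $U_\lambda$ is merely bounded. The hilbertian theory is therefore essentially complete.

Invariant Banach spaces have been studied for just as long (cf.~\cite{RT,AFP,AU} and the survey~\cite{Survey}), and for them the gaps of $\Wc$ disappear. The weighted Bergman spaces are $U_\lambda$-invariant subspaces of $L^p$ whenever $p\lambda>2(\gamma-1)$, and the Hardy space $H^p(D)$ is one when $p\lambda=2d/r$. Thus every $\lambda>0$ occurs if $p$ is large. Since the gaps of $\Wc$ come from the signature of a hermitian form, one may suspect that they are peculiar to the exponent $2$.

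The same question arises in two other subjects. Non-zero Siegel modular forms have their weights in $\Wc$, and those of small weight are automatically square-integrable. This is due to Resnikoff, Freitag, and Weissauer (cf.~\cite{Resnikoff,Freitag,Weissauer}, and~\cite{Ma} for differential forms on other locally symmetric varieties), and rests on the expansions at the cusps. In probability, every $\lambda\in\Wc$ gives rise to an invariant Gaussian holomorphic function (cf.~\cite{HKPV} for the disc). Many non-Gaussian invariant random functions are known on the disc, and they may have no finite moments at all (cf.~\cite{Krishnapur,IK}). For such a function there is neither a covariance kernel nor a cusp to work with.

\medskip

In this paper we show that the gaps of the Wallach set persist without any Hilbert structure. We assume that $r\geq2$, since there are no gaps when $r=1$.

Our central result concerns a random non-zero $f\in\Hol(D)$ whose law is $U_\lambda$-invariant. If $r\geq3$ we make no further assumption, while if $r=2$ we assume that $\log^+|f(0)|$ is integrable. We prove that, if the law is ergodic, then
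\[
\mathbb{E}\,|f(0)|^q<\infty\qquad\text{for every $q>0$ such that } q\lambda<2d/r
\]
(Theorem~\ref{teo:moments}). The bound $2d/r$ cannot be improved in general. As a consequence, \emph{such a random function exists if and only if $\lambda\in\Wc$} (Theorem~\ref{teo:wallach}).

We then turn to function spaces. Take $p\geq1$, not an even integer, such that $p\lambda<2d/r$. We prove that \emph{$U_\lambda$ acts isometrically on a non-zero space of holomorphic functions which is isometric to a subspace of $L^p$ if and only if $\lambda\in\Wc$} (Theorem~\ref{teo:Lp}). Hence the Hardy spaces mark the exact point at which the Wallach set ceases to be an obstruction. For $p<2$, and in fact for $p\leq 4d/(ar(r-1))$, this settles the existence problem for all real $\lambda$.

Finally, for $r\geq3$, we prove that \emph{the intensities of the ergodic invariant random divisors in $D$ with locally square-integrable volume are exactly the elements of $\Wc$} (Theorem~\ref{teo:div}). In particular, a non-empty invariant random hypersurface of this kind cannot be arbitrarily sparse, and it has only finitely many irreducible components.

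Some questions remain open. We do not know whether the logarithmic moment is needed when $r=2$. We do not treat the exponents $p=4,6,\dots$, nor actions on subspaces of $L^p$ which are bounded but not isometric, nor the weights $\lambda\notin\Wc$ with $p\lambda>2d/r$.

As for the methods, the positivity of a hermitian form is replaced by two estimates on entropy. The plurisubharmonicity of $\log|f|$ bounds from above the entropy of the measure obtained by weighting with $|f(0)|^q$. On the other hand, a measure which is far from all invariant measures has at least as much entropy as some flag manifold of $G$, and the relevant minimum $2d/r$ is attained on the \v Silov boundary (Theorem~\ref{teo:entropy}). We deduce this from the structure theorem of Nevo and Zimmer~\cite{NZ}. Its consequences for the entropy of \emph{stationary} measures are well known (cf.~\cite{BZ}), and a qualitative entropy gap for quasi-invariant measures follows from property (T) (cf.~\cite{Nevo,BHT}). The idea of applying~\cite{NZ} to limits of Ces\`aro means appears in~\cite{FG} (cf.\ also~\cite{GMSY}), and that of taking limits of Radon--Nikodym factors appears in~\cite{SS}.

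\medskip

The paper is organized as follows. Section~\ref{sec:2} fixes the notation and states the results that we quote. Section~\ref{sec:3} contains the lower bound on the entropy. Sections~\ref{sec:4}, \ref{sec:5}, and~\ref{sec:6} deal with random functions, subspaces of $L^p$, and random divisors, respectively. We work on bounded domains; the Cayley transform carries everything over to the Siegel domains of~\cite{Calzi}.

\section{Preliminaries}\label{sec:2}

\subsection{General Notation}

From now on, $D\subseteq\C^d$ is an irreducible bounded symmetric domain of rank $r\geq2$ in its circular convex realization, and $\dist$ is its Bergman distance. See~\cite{Loos,FK} for the following facts. The group $G$ is a connected simple Lie group with trivial centre and real rank $r$. The stabilizer $K$ of $0$ is a maximal compact subgroup, acts linearly, and contains the circle group $\T$. We write $\mathrm{d}k$ for its normalized Haar measure and $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for the Cartan decomposition. The $K$-bi-invariant finite measures on $G$ commute under convolution.

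There are $e_1,\dots,e_r\in\C^d$ and a basis $H_1,\dots,H_r$ of a maximal abelian subspace of $\mathfrak p$ such that $\exp(\sum_j t_jH_j)0=\sum_j\tanh(t_j)e_j$. In the dual basis, the restricted roots are $\pm\varepsilon_i\pm\varepsilon_j$ ($i\ne j$), $\pm2\varepsilon_j$, and $\pm\varepsilon_j$. Their multiplicities are $a$, $1$, and $2b$ (possibly $b=0$), and
\begin{equation}\label{eq:dr}
2d/r=2+2b+a(r-1).
\end{equation}
We set $b_t=\exp(t(H_1+\dots+H_r))$. The \v Silov boundary is $S=K(e_1+\dots+e_r)$, and $\sigma$ is its $K$-invariant probability measure. The action of $G$ extends smoothly to $\overline D$ and preserves $S$, and $g^{-1}\sigma=|Jg|^{2d/(r\gamma)}\sigma$. In particular, $U_\lambda$ is isometric on $H^p(D)$ when $p\lambda=2d/r$.

\subsection{The Wallach Set}

The Bergman kernel of $D$ is a multiple of $h^{-\gamma}$, where $h$ is a sesquiholomorphic polynomial such that $h(\,\cdot\,,0)=1$, $h(z,z)=\prod_j(1-x_j^2)$ for $z=\sum_j x_je_j$ with real $x_j$, and
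\begin{equation}\label{eq:h}
h(gz,gw)^\gamma=Jg(z)\,h(z,w)^\gamma\,\overline{Jg(w)}.
\end{equation}

\begin{prop}[\cite{VR,Wallach,FK}]\label{prop:W}
The kernel $h^{-\lambda}$ is positive semi-definite if and only if $\lambda\in\Wc$. In this case, $U_\lambda$ is isometric on the Hilbert space $\Ac_\lambda$ with reproducing kernel $h^{-\lambda}$.
\end{prop}

\begin{deff}
Take $\lambda\in\R$. For $z,w\in D$, $f\in\Hol(D)$, and $g\in G$, we set
\begin{gather*}
\Kc_w=h(\,\cdot\,,w)^{-\lambda},\qquad u_f(z)=\log|f(z)|+\frac\lambda2\log h(z,z),\\
\ell(g)=-\frac12\log h(g0,g0).
\end{gather*}
For a measure $\theta$ on $G$, we write $\ell(\theta)=\int\ell\dd\theta$.
\end{deff}

By~\eqref{eq:h}, with matching branches of the powers,
\begin{equation}\label{eq:cov}
U_\lambda(g)\Kc_w=\overline{Jg(w)^{\lambda/\gamma}}\,\Kc_{gw},\qquad u_{U_\lambda(g)f}=u_f\circ g^{-1}.
\end{equation}
The function $\ell$ is $K$-bi-invariant and equals $\sum_j\log\cosh t_j$ at $\exp(\sum_j t_jH_j)$, so that $\ell(g^{-1})=\ell(g)$. Since $\log|Jg|$ is pluriharmonic, \eqref{eq:h} gives $\int_K\ell(gkg')\dd k=\ell(g)+\ell(g')$. Hence $\ell(\theta*\theta')=\ell(\theta)+\ell(\theta')$ for $K$-bi-invariant probability measures. Since $\log|f|$ is plurisubharmonic and $\T\subseteq K$,
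\begin{equation}\label{eq:submean}
u_f(0)\leq\int_Ku_f(kg0)\dd k+\lambda\ell(g).
\end{equation}

\subsection{Rigidity in Higher Rank}

We shall use three known theorems. The first one is~\cite[Theorem 1.1]{Oh}, applied to the strongly orthogonal roots $2\varepsilon_1,\dots,2\varepsilon_r$.

\begin{prop}\label{prop:Oh}
There is $C>0$ such that, setting $\xi(t)=C(1+t)^r\ee^{-rt}$,
\[
|\langle\pi(b_t)v\,|\,v'\rangle|\leq\xi(t)\|v\|\|v'\|\qquad(t\geq0)
\]
for every continuous unitary representation $\pi$ of $G$ without non-zero invariant vectors and for all $K$-fixed vectors $v,v'$.
\end{prop}

By a $G$-space we mean a standard Borel space with a Borel action of $G$. For probability measures $\theta$ on $G$ and $\nu$ on a $G$-space, we set $\theta*\nu=\int g\nu\dd\theta(g)$. For a parabolic subgroup $Q$, we denote by $\nu_Q$ the $K$-invariant probability measure on $G/Q$.

\begin{prop}[{\cite[Theorem 1]{NZ}}]\label{prop:NZ}
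Let $\mu$ be an absolutely continuous $K$-bi-invariant probability measure on $G$ whose support generates $G$ as a semigroup. Let $\nu$ be an ergodic probability measure on a $G$-space such that $\mu*\nu=\nu$. Then, either $\nu$ is $G$-invariant, or there are a parabolic subgroup $Q\ne G$ and a measurable equivariant map to $G/Q$ which sends $\nu$ to $\nu_Q$.
\end{prop}

\begin{prop}[{\cite[II.3 and V.3]{BW}}]\label{prop:BW}
Let $\pi$ be a non-trivial irreducible unitary representation of $G$ on which the Casimir operator vanishes. Then, $\mathrm{Hom}_K(\Lambda^j\mathfrak p,\pi)=H^j(\mathfrak g,K;\pi)=0$ for every $j<r$.
\end{prop}

\subsection{Relative Entropy}

For probability measures $\nu,\nu'$, we set $\Ent(\nu|\nu')=\int\log(\mathrm d\nu/\mathrm d\nu')\dd\nu$ if $\nu\ll\nu'$, and $\Ent(\nu|\nu')=\infty$ otherwise. This quantity is non-negative and jointly convex, and it does not increase when both measures are pushed forward by the same map. In particular,
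\begin{equation}\label{eq:ent}
\nu(B)\log(1/\nu'(B))\leq\Ent(\nu|\nu')+\log2
\end{equation}
for every measurable set $B$. On a $G$-space, we define
\[
I_\theta(\nu)=\int_G\Ent(g\nu\,|\,\theta*\nu)\dd\theta(g),
\]
which is a convex function of $\nu$. The chain rule for densities gives
\[
\int_G\Ent(g\nu|\nu')\dd\theta(g)=I_\theta(\nu)+\Ent(\theta*\nu|\nu').
\]
Take first $\nu'=\nu$. Then take $\nu'=g'^{-1}(\theta'*\theta*\nu)$ and integrate in $\mathrm d\theta'(g')$. We obtain
\begin{equation}\label{eq:I}
I_\theta(\nu)\leq\int_G\Ent(g\nu|\nu)\dd\theta(g),\qquad I_{\theta'*\theta}(\nu)=I_\theta(\nu)+I_{\theta'}(\theta*\nu).
\end{equation}

\section{Measures with Slowly Growing Entropy}\label{sec:3}

\begin{deff}
For a probability measure $\nu$ on a $G$-space, we set $\Inv(\nu)=\sup_m\int\sqrt{\mathrm d\nu\,\mathrm dm}$, where $m$ runs through the $G$-invariant positive measures of mass at most $1$.
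\end{deff}

\begin{teo}\label{teo:entropy}
Take $c\in[0,2d/r)$ and $C\geq0$. Then, there is $\eta>0$ such that $\Inv(\nu)\geq\eta$ for every $K$-invariant probability measure $\nu$, on any $G$-space, such that
\begin{equation}\label{eq:hyp}
\Ent(g\nu|\nu)\leq c\,\ell(g)+C\qquad\text{for every } g\in G.
\end{equation}
\end{teo}

Notice that the statement fails for $c=2d/r$, since $\Ent(g\sigma|\sigma)=(2d/r)\ell(g)$ and $S$ carries no invariant probability measure. We first deal with the flag manifolds.

\begin{lem}\label{lem:flag}
Take $c\in[0,2d/r)$. Then, there is a compactly supported $\mu$ as in Proposition~\ref{prop:NZ} such that $\int\Ent(g\nu_Q|\nu_Q)\dd\mu(g)>c\,\ell(\mu)$ for every parabolic subgroup $Q\neq G$.
\end{lem}

\begin{proof}
By monotonicity and conjugation, we may assume that $Q$ is maximal and that the Lie algebra $\mathfrak n$ of its unipotent radical is the sum of the root spaces of the roots which are positive on $H_1+\dots+H_j$, for some $j\in\{1,\dots,r\}$. Among these roots, those which do not vanish on $H_1$ are $2\varepsilon_1$, $\varepsilon_1$, $\varepsilon_1+\varepsilon_i$ for $i>1$, and $\varepsilon_1-\varepsilon_i$ for $i>j$. By~\eqref{eq:dr}, the trace of $\operatorname{ad}H_1$ on $\mathfrak n$ is $2d/r+a(r-j)\geq2d/r$.

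Let $G$ act on $\Lambda^{\dim\mathfrak n}\mathfrak g$, endowed with a $K$-invariant scalar product for which $\exp\mathfrak p$ acts by symmetric operators. Let $v$ be a unit vector in $\Lambda^{\dim\mathfrak n}\mathfrak n$. The Jacobian of $g$ at $kQ$ with respect to $\nu_Q$ is $\|gkv\|^{-1}$, so that
\[
\Ent(g\nu_Q|\nu_Q)=\int_K\log\|gkv\|\dd k.
\]
For $t\geq0$, we have
\[
\|\exp(tH_1)kv\|\geq|\langle kv\,|\exp(tH_1)v\rangle|\geq \ee^{(2d/r)t}|\langle kv\,|\,v\rangle|.
\]
The function $k\mapsto\langle kv\,|\,v\rangle$ is real analytic and not identically zero on the connected group $K$, so that the logarithm of its modulus is integrable.

Let $\mu_t$ be the law of $g'\exp(tH_1)k'$, where $g'$ and $k'$ are independent and uniformly distributed on $\{g\colon\dist(0,g0)\leq1\}$ and on $K$. This measure is $K$-bi-invariant and absolutely continuous. Its support is compact, has interior points, and is symmetric (since $-1$ belongs to the Weyl group), hence generates $G$ as a semigroup. By the above,
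\[
\int\Ent(g\nu_Q|\nu_Q)\dd\mu_t(g)\geq(2d/r)t-C'\qquad\text{and}\qquad\ell(\mu_t)\leq t+C',
\]
with $C'$ independent of $t$. It then suffices to take $t$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:entropy}]
Assume by contradiction that there are $K$-invariant probability measures $\nu$ which satisfy~\eqref{eq:hyp} and for which $\Inv(\nu)$ is arbitrarily small. Take $\mu$ as in Lemma~\ref{lem:flag}.

\textsc{Step I.} Let $\kappa$ be the $K$-bi-invariant probability measure on $G$ whose density is proportional to $\ee^{-L\dist(0,g0)}$, where $L$ is so large that $\kappa$ is well defined and $\ell(\kappa)<\infty$. For $\nu$ as above and $n\geq1$, set
\[
\theta_n=\frac1n\sum_{j=0}^{n-1}\mu^{*j}*\kappa,\qquad\nu_n=\theta_n*\nu .
\]
By~\eqref{eq:I} and~\eqref{eq:hyp},
\[
\sum_{j=0}^{n-1}I_\mu(\mu^{*j}*\kappa*\nu)\leq I_{\mu^{*n}*\kappa}(\nu)\leq cn\,\ell(\mu)+c\,\ell(\kappa)+C.
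\]
Using the convexity of $I_\mu$, we get
\begin{equation}\label{eq:almost}
I_\mu(\nu_n)\leq c\,\ell(\mu)+\frac{c\,\ell(\kappa)+C}n,\qquad\|\mu*\nu_n-\nu_n\|\leq\frac2n .
\end{equation}

Let us show that $\nu$ may be chosen, depending on $n$, so that $\Inv(\nu_n)\leq1/n$. By convexity, $\Ent(\nu_n|\nu)\leq C_n$, where $C_n=c\,\ell(\theta_n)+C$. Let $m$ be invariant with mass at most $1$, and let $B$ be the set where $\mathrm d\nu\leq\mathrm dm$. Both $\nu(B)$ and $m(B^c)$ are at most $\Inv(\nu)$. By~\eqref{eq:ent},
\[
\int\sqrt{\mathrm d\nu_n\,\mathrm dm}\leq\nu_n(B)^{1/2}+m(B^c)^{1/2}\leq\Big(\frac{C_n+\log2}{\log(1/\Inv(\nu))}\Big)^{1/2}+\Inv(\nu)^{1/2},
\]
which tends to $0$ with $\Inv(\nu)$. We fix such a choice for every $n$.

\textsc{Step II.} We now move all the $\nu_n$ to one compact space. Let $\Lc$ be the space of $L$-Lipschitz functions $\beta\colon D\to\R$ such that $\beta(0)=0$, endowed with the topology of locally uniform convergence. It is compact and metrizable, and $G$ acts continuously on it by $(g\beta)(z)=\beta(g^{-1}z)-\beta(g^{-1}0)$. Call a probability measure $\tau$ on $\Lc$ \emph{conformal} if
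\[
\mathrm d(g\tau)(\beta)=\ee^{\beta(g0)}\dd\tau(\beta)\qquad\text{for every }g\in G.
\]
This condition is preserved under weak limits.

Since $\kappa$ commutes with $\mu$, we have $\nu_n=\kappa*\nu'_n$ for some probability measure $\nu'_n$. Therefore, $g\nu_n\leq\ee^{L\dist(g0,g'0)}g'\nu_n$ for all $g,g'\in G$. Choose versions of the derivatives $\mathrm d(g\nu_n)/\mathrm d\nu_n$ for $g0$ in a countable dense subset of $D$, and extend them by continuity. This gives a measurable map $\Phi_n$ with values in $\Lc$ such that, for every $g\in G$,
\[
\frac{\mathrm d(g\nu_n)}{\mathrm d\nu_n}(y)=\ee^{\Phi_n(y)(g0)}\qquad\text{for almost every }y.
\]
By the chain rule, $\Phi_n(gy)=g\Phi_n(y)$ almost everywhere. Hence the image $\tau_n$ of $\nu_n$ under $\Phi_n$ is conformal. Consider the continuous functions
\[
M(\beta)=\int_G\ee^{\beta(g0)}\dd\mu(g),\qquad N(\beta)=\int_G\beta(g0)\,\ee^{\beta(g0)}\dd\mu(g)
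\]
on $\Lc$, and observe that
\[
\|\mu*\nu_n-\nu_n\|=\int|M-1|\dd\tau_n,\qquad I_\mu(\nu_n)=\int(N-M\log M)\dd\tau_n .
\]
Let $\tau$ be a weak limit point of $(\tau_n)$. By~\eqref{eq:almost}, $\tau$ is a conformal measure concentrated on $\{M=1\}$, and
\begin{equation}\label{eq:N}
\int N\dd\tau\leq c\,\ell(\mu).
\end{equation}

\textsc{Step III.} Let us prove that $\tau(\{0\})=0$. Consider the unitary representation $\pi(g)\phi=(\mathrm d(g\nu_n)/\mathrm d\nu_n)^{1/2}\,\phi\circ g^{-1}$ in $L^2(\nu_n)$. The constant $1$ is $K$-fixed. If $\phi$ is an invariant unit vector, then $|\phi|^2\nu_n$ is an invariant probability measure, so that $|\langle1|\phi\rangle|\leq\Inv(\nu_n)\leq1/n$. Proposition~\ref{prop:Oh} then gives
\[
\int\ee^{\beta(b_t0)/2}\dd\tau_n(\beta)=\langle\pi(b_t)1\,|\,1\rangle\leq\xi(t)+n^{-2}.
\]
Hence $\tau(\{0\})\leq\int\ee^{\beta(b_t0)/2}\dd\tau(\beta)\leq\xi(t)$ for every $t\geq0$, and we let $t\to\infty$.

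\textsc{Step IV.} The conformal measures concentrated on $\{M=1\}$ form a metrizable compact convex set, and each of them satisfies $\mu*\tau'=\tau'$. The extreme points are ergodic, because the normalized restriction of a conformal measure to an invariant set is conformal. By Choquet's theorem, $\tau$ is an average of extreme points $\tau'$. The only invariant conformal measure is $\delta_0$, so that almost every $\tau'$ is not invariant by \textsc{Step III}. For such a $\tau'$, Proposition~\ref{prop:NZ} provides $Q\neq G$ such that
\[
\int N\dd\tau'=\int\Ent(g\tau'|\tau')\dd\mu(g)\geq\int\Ent(g\nu_Q|\nu_Q)\dd\mu(g)>c\,\ell(\mu).
\]
This contradicts~\eqref{eq:N}.
\end{proof}

\section{Invariant Random Holomorphic Functions}\label{sec:4}

\begin{deff}
Take $\lambda\in\R$. We denote by $Y$ the Polish space $(\Hol(D)\setminus\{0\})/\T$, on which $U_\lambda$ induces a continuous action of $G$. A \emph{$\lambda$-invariant law} is a probability measure $m$ on $Y$ which is invariant under this action. If $r=2$, and only in this case, we also require that
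\begin{equation}\label{eq:log}
\int_Y\log^+|f(0)|\dd m(f)<\infty .
\end{equation}
\end{deff}

Expressions such as $|f(z)|$ and $f(z)\overline{f(w)}$ are well defined on $Y$. By~\eqref{eq:cov}, the distribution of $u_f(z)$ does not depend on $z$. Fubini's theorem then shows that $f(0)\ne0$ almost surely. Almost every ergodic component of a $\lambda$-invariant law is a $\lambda$-invariant law.

\begin{ex}\label{ex:gauss}
Take $\lambda\in\Wc$, an orthonormal basis $(f_j)$ of $\Ac_\lambda$, and independent standard complex Gaussian variables $x_j$. Then, $\sum_jx_jf_j$ converges almost surely in $\Hol(D)$, and its covariance is $h^{-\lambda}$. Its law is $\lambda$-invariant by~\eqref{eq:h}.
\end{ex}

\begin{ex}\label{ex:modular}
Let $\Gamma$ be a lattice in $G$, and let $f\ne0$ be a holomorphic automorphic form of weight $\lambda$ with a unitary multiplier system, that is, a $\Gamma$-fixed point of $Y$. The image of the invariant probability measure of $G/\Gamma$ under $g\Gamma\mapsto U_\lambda(g)f$ is invariant and ergodic. It satisfies~\eqref{eq:log} if $f$ has moderate growth.
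\end{ex}

\begin{teo}\label{teo:moments}
Take $\lambda\in\R$ and $0<p<q$ such that $q\lambda<2d/r$. Then, there is $C>0$ such that, for every ergodic $\lambda$-invariant law $m$,
\[
\Big(\int_Y|f(0)|^q\dd m(f)\Big)^{1/q}\leq C\Big(\int_Y|f(0)|^p\dd m(f)\Big)^{1/p}<\infty .
\]
\end{teo}

\begin{teo}\label{teo:wallach}
Take $\lambda\in\R$. Then, a $\lambda$-invariant law exists if and only if $\lambda\in\Wc$. If $\lambda<d/r$ and $m$ is an ergodic $\lambda$-invariant law, then there is $c_m\in(0,\infty)$ such that
\begin{equation}\label{eq:covariance}
\int_Yf(z)\overline{f(w)}\dd m(f)=c_m\,h(z,w)^{-\lambda}\qquad(z,w\in D).
\end{equation}
\end{teo}

Through Example~\ref{ex:modular}, these theorems contain the results on the weights and the square-integrability of scalar modular forms recalled in the Introduction. The same example shows that the range of $q$ is sharp. On the Siegel upper half-space of degree $r$ one has $2d/r=r+1$. If $f$ is a modular form of weight $\lambda$ with non-zero constant term, then $\int|f|^q(\det y)^{q\lambda/2-r-1}\dd x\dd y$ diverges at the cusp for $q\lambda\geq r+1$.

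The proof of Theorem~\ref{teo:moments} requires one finite moment to start from. The following lemma provides it.

\begin{lem}\label{lem:small}
Let $m$ be an ergodic $\lambda$-invariant law. Then, $\int_Y|f(0)|^\epsilon\dd m(f)<\infty$ for some $\epsilon>0$.
\end{lem}

\begin{proof}
For a $K$-invariant function $\phi$ on $Y$, set $P_t\phi(f)=\int_K\phi(U_\lambda(kb_t)^{-1}f)\dd k$. Then, $P_t$ is a positive contraction for the norms of $L^1(m)$ and $L^\infty(m)$. By ergodicity and Proposition~\ref{prop:Oh},
\begin{equation}\label{eq:mix}
|\langle P_t\phi|\psi\rangle|\leq\|\phi\|_1\|\psi\|_1+\xi(t)\|\phi\|_2\|\psi\|_2
\end{equation}
for $K$-invariant $\phi,\psi\in L^2(m)$. We shall prove that $u\colon f\mapsto u_f(0)$ has an exponentially decaying upper tail.

\textsc{Step I.} Assume that~\eqref{eq:log} holds. Fix $t$ so that $\xi(t)\leq1/4$, and $s$ so that $A=\{u>s\}$ has measure at most $1/4$. By~\eqref{eq:mix}, the operator $R\colon\phi\mapsto\one_AP_t(\one_A\phi)$ has norm at most $1/2$ on the $K$-invariant functions in $L^2(m)$. By density, $R^n\phi\to0$ in $L^1(m)$ for every $K$-invariant $\phi\in L^1(m)$.

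Set $\phi=(u-s)_+\in L^1(m)$ and $c=|\lambda|\ell(b_t)+1$. By~\eqref{eq:submean}, $\phi\leq R\phi+c\one_A$. Iterating, we get $\phi\leq c\sum_{j\geq0}R^j\one_A$. Since $R^j\one_A\leq1$,
\[
\int(\phi-cn)_+\dd m\leq c\sum_{j\geq n}\|R^j\one_A\|_2\leq c\,2^{1-n}
\]
for every $n\geq0$. The assertion follows in this case.

\textsc{Step II.} Assume that $r\geq3$. Set $u^*(f)=\max\{u_f(z)\colon\dist(0,z)\leq1\}$ and $A_s=\{u^*>s\}$. We claim that there is $c>0$ with the following property: for every sufficiently large $t$ there is $C_t>0$ such that
\begin{equation}\label{eq:claim}
P_t\one_{A_s}\geq c\,\ee^{-2t}\quad\text{on }A_{s+C_t},\qquad\text{for every }s\in\R .
\end{equation}
Put $\rho=\tanh t$. Then, $P_t\one_{A_s}(f)=\sigma(E)$, where $E$ is the set of $\zeta\in S$ such that $u_f>s$ at some point within distance $1$ of $\rho\zeta$. For large $t$, every $z$ with $\dist(0,z)\leq1$ may be written as $\rho\cdot g(0)$, with $g$ in a fixed compact subset of $G$. Such $g$ are uniformly Lipschitz on $\overline D$ for the Euclidean distance, and satisfy $g\sigma\leq C\sigma$. Further,
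\[
\dist(\rho z',\rho z'')\leq C\ee^{2t}|z'-z''|\qquad(z',z''\in\overline D).
\]
Indeed, the convex set $\rho\overline D$ lies at Euclidean distance at least $C^{-1}\ee^{-2t}$ from $\partial D$, and the Bergman and Kobayashi metrics of $D$ are comparable by homogeneity.

Let $C_t$ be $1$ plus the oscillation of $z\mapsto\frac\lambda2\log h(z,z)$ on $\rho\overline D$. Take $f\in A_{s+C_t}$, and take $z=\rho\cdot g(0)$ as above such that $u_f(z)>s+C_t$. Fix $\zeta\in S$ and apply the maximum principle to $x\mapsto f(\rho\cdot g(x\zeta))$ on the closed unit disc. We find $x_0\in\T$ such that $|f(\rho\cdot g(x_0\zeta))|\geq|f(z)|$, whence $u_f(\rho\cdot g(x_0\zeta))>s$. Therefore, $g(x\zeta)\in E$ for all $x$ in an arc around $x_0$ whose length is a fixed multiple of $\ee^{-2t}$. Integrating in $\zeta$ and using the $\T$-invariance of $\sigma$, we see that $(g\sigma)(E)$, hence also $\sigma(E)$, is at least a fixed multiple of $\ee^{-2t}$. This proves~\eqref{eq:claim}.

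Since $r\geq3$, we may fix a large $t$ such that $\xi(t)\leq c\,\ee^{-2t}/4$. By~\eqref{eq:claim} and~\eqref{eq:mix},
\[
c\,\ee^{-2t}m(A_{s+C_t})\leq m(A_s)m(A_{s+C_t})+\xi(t)\sqrt{m(A_s)m(A_{s+C_t})}.
\]
For all large $s$ we have $m(A_s)\leq c\,\ee^{-2t}/2$, and then $m(A_{s+C_t})\leq m(A_s)/4$. Since $u\leq u^*$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:moments}]
\textsc{Step I.} Take $\epsilon\in(0,q]$ and a Lipschitz function $\chi\colon\R\to\R$ such that $\epsilon\leq\chi'\leq q$ and such that $Z=\int\ee^{\chi(u_f(0))}\dd m(f)$ is finite. The probability measure $\nu=Z^{-1}\ee^{\chi(u_f(0))}m$ is $K$-invariant, and
\[
\frac{\mathrm d(g\nu)}{\mathrm d\nu}(f)=\ee^{\chi(u_f(g0))-\chi(u_f(0))}.
\]
Fix $g\in G$, and consider the following functions of $(f,k)\in Y\times K$:
\[
\delta=u_f(0)-u_f(kg0),\qquad\Delta=\chi(u_f(0))-\chi(u_f(kg0)).
\]
The negative part of $\delta$ satisfies $\delta_-\leq\Delta_-/\epsilon\leq\ee^{-\Delta}/\epsilon$, and $\iint\ee^{-\Delta}\dd\nu\dd k=1$. Hence Fubini's theorem applies to $\delta$, and $\iint\delta\dd\nu\dd k\leq\lambda\ell(g)$ by~\eqref{eq:submean}. Since $\Delta\leq q\delta_+=q\delta+q\delta_-$ and $\nu$ is $K$-invariant,
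\begin{equation}\label{eq:upper}
\Ent(g^{-1}\nu|\nu)=\Ent(\nu|g\nu)=\iint\Delta\dd\nu\dd k\leq q\lambda_+\ell(g)+q/\epsilon .
\end{equation}
By Theorem~\ref{teo:entropy}, $\Inv(\nu)\geq\eta$ for some $\eta>0$ which depends only on $D$, $\lambda$, $q$, and $\epsilon$. By ergodicity, the $m$-absolutely continuous part of a finite invariant measure is a multiple of $m$. Therefore,
\begin{equation}\label{eq:reverse}
\eta Z^{1/2}\leq\int_Y\ee^{\chi(u_f(0))/2}\dd m(f).
\end{equation}

\textsc{Step II.} Take $\epsilon\leq q$ as in Lemma~\ref{lem:small}, and apply~\eqref{eq:reverse} to $\chi_n(x)=\min(qx,\epsilon x+n)$. The corresponding integrals $Z_n$ are finite, and $\eta$ does not depend on $n$. Choose $s$ so that $m(\{u_f(0)>s\})\leq\eta^2/4$. Splitting the integral at the level $s$ and using the Cauchy--Schwarz inequality, we get
\[
\eta Z_n^{1/2}\leq\ee^{qs/2}+\frac\eta2Z_n^{1/2}.
\]
Thus $Z_n\leq4\eta^{-2}\ee^{qs}$, and $\int|f(0)|^q\dd m<\infty$ by monotone convergence.

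We may now apply~\eqref{eq:reverse} with $\epsilon=q$ and $\chi(x)=qx$. This is the asserted inequality for $p=q/2$, with a constant independent of $m$. H\"older's inequality gives the other values of $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:wallach}]
For $\lambda\in\Wc$, existence follows from Example~\ref{ex:gauss}. Every $\lambda\geq d/r$ belongs to $\Wc$ by~\eqref{eq:dr}. Assume then that $\lambda<d/r$ and that a $\lambda$-invariant law $m$ exists. We may assume that $m$ is ergodic.

By Theorem~\ref{teo:moments} with $q=2$, the number $c_m=\int|f(0)|^2\dd m$ is finite, and it is clearly positive. By invariance, $\int|f(z)|^2\dd m=c_mh(z,z)^{-\lambda}$ for every $z\in D$. The sub-mean value inequality then shows that $\sup_B|f|^2$ is integrable for every compact subset $B$ of $D$. Hence both sides of~\eqref{eq:covariance} are sesquiholomorphic. They agree on the diagonal, hence everywhere. In particular, $h^{-\lambda}$ is positive semi-definite, so that $\lambda\in\Wc$ by Proposition~\ref{prop:W}.
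\end{proof}

\section{M\"obius-Invariant Subspaces of $L^p$}\label{sec:5}

\begin{deff}
Take $\lambda\in\R$ and $p\in[1,\infty)$. A \emph{$(\lambda,p)$-space} is a non-zero Banach space $X$ which embeds continuously into $\Hol(D)$, on which every $U_\lambda(g)$ induces an isometry, and which is linearly isometric to a subspace of the complex space $L^p(0,1)$.
\end{deff}

We do not assume that the embedding into $L^p(0,1)$ is related to the action of $G$ in any way.

\begin{teo}\label{teo:Lp}
Take $\lambda\in\R$ and $p\in[1,\infty)$. If $\lambda\in\Wc$, then $\Ac_\lambda$ is a $(\lambda,p)$-space.

Conversely, assume that $p$ is not an even integer and that $p\lambda<2d/r$, and let $X$ be a $(\lambda,p)$-space. Then, the following hold:
\begin{enumerate}
\item[\textnormal{(1)}] $\lambda\in\Wc$;
\item[\textnormal{(2)}] $X$ contains the linear span $V$ of the $\Kc_w$, $w\in D$, and there is a $\lambda$-invariant law $m$ such that, for all finite sums,
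\begin{equation}\label{eq:rep}
\Big\|\sum_jc_j\Kc_{w_j}\Big\|_X^p=\int\Big|\sum_j\overline{c_j}f(w_j)\Big|^p\dd m(f);
\end{equation}
\item[\textnormal{(3)}] there is $C>0$ such that $\|\cdot\|_{\Ac_\lambda}\leq C\|\cdot\|_X$ on $V$ if $p>2$, while $\|\cdot\|_X\leq C\|\cdot\|_{\Ac_\lambda}$ on $V$ if $p<2$ and $\lambda<d/r$.
\end{enumerate}
\end{teo}

Since $H^p(D)$ is a $(2d/(rp),p)$-space, the condition $p\lambda<2d/r$ cannot be relaxed on any domain. Notice that the inequalities in (3) go in the direction opposite to those for the Bergman spaces with a fixed $\lambda$, which increase with $p$. Since every $\lambda\notin\Wc$ is smaller than $a(r-1)/2$, we get the following consequence.

\begin{cor}
Assume that $p$ is not an even integer and that
\[
1\leq p\leq\frac{4d}{ar(r-1)}=2+\frac{4(1+b)}{a(r-1)}.
\]
Then, a $(\lambda,p)$-space exists if and only if $\lambda\in\Wc$.
\end{cor}

We pass from isometries to quasi-invariant measures in the usual way (cf.~\cite{Hardin}), by means of the following theorem of Rudin~\cite{Rudin}.

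\begin{prop}\label{prop:Rudin}
Assume that $p>0$ is not an even integer. Let $\nu,\nu'$ be finite measures, and take $\phi_1,\dots,\phi_n\in L^p(\nu)$ and $\phi'_1,\dots,\phi'_n\in L^p(\nu')$ such that
\[
\int\Big|1+\sum_jc_j\phi_j\Big|^p\dd\nu=\int\Big|1+\sum_jc_j\phi'_j\Big|^p\dd\nu'
\]
for every $c\in\C^n$. Then, $(\phi_j)$ and $(\phi'_j)$ have the same distribution in $\C^n$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{teo:Lp}]
A separable Hilbert space embeds isometrically into $L^p(0,1)$ by means of Gaussian variables. This proves the first assertion. Now let $X$ be as in the second one.

\textsc{Step I.} The space $X$ is separable, so that its Borel $\sigma$-algebra is generated by the point evaluations. The lift of $U_\lambda$ to the universal covering of $G$ is therefore a measurable isometric representation in a separable Banach space, hence is strongly continuous. By invariance, there is $f\in X$ such that $f(0)\neq0$. Averaging $f$ over $\T$, we see that $1\in X$, and we may assume that $\|1\|_X=1$. By~\eqref{eq:cov}, $\Kc_w\in X$ and the mapping $w\mapsto\Kc_w\in X$ is continuous. This mapping satisfies the Cauchy formula in $\overline w$, as one checks pointwise, hence is antiholomorphic.

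Let $\iota\colon X\to L^p(0,1)$ be a linear isometry. Expand $w\mapsto\overline{\iota\Kc_w}$ in power series on countably many small polydiscs covering $D$. These series converge absolutely in $L^p$, hence almost everywhere, and their sums agree on the overlaps outside a null set. We thus get a measurable mapping $x\mapsto f_x\in\Hol(D)$ such that, for every $w\in D$, $\overline{\iota\Kc_w(x)}=f_x(w)$ for almost every $x$. Its distribution, restricted to $\Hol(D)\setminus\{0\}$, induces a finite measure $m_0$ on $Y$ which satisfies~\eqref{eq:rep}. This measure need not be invariant.

\textsc{Step II.} Consider the $G$-space $Y'=(\Hol(D)\setminus\{0\})/\C^*$. For $w\in D$, let $\nu_w$ be the image in $Y'$ of the measure $\ee^{pu_f(w)}m_0$. We claim that the $\nu_w$ do not change if $m_0$ is replaced by another finite measure $m_0'$ satisfying~\eqref{eq:rep}. By Fubini's theorem, for almost every $w_0\in D$ we have $f(w_0)\ne0$ almost everywhere for both $m_0$ and $m_0'$. Fix such a $w_0$. Apply Proposition~\ref{prop:Rudin} to the measures $|f(w_0)|^pm_0$ and $|f(w_0)|^pm_0'$ and to the functions $f(w_j)/f(w_0)$, where $(w_j)_{j\geq1}$ is dense in $D$. This proves the claim for $\nu_{w_0}$. The claim follows for every $w$, since
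\[
\nu_w=\ee^{p(u_f(w)-u_f(w_0))}\nu_{w_0}.
\]

Since $U_\lambda$ is isometric on $X$, \eqref{eq:cov} shows that $gm_0$ satisfies~\eqref{eq:rep} for every $g\in G$. By the claim, $g\nu_w=\nu_{gw}$. In particular, $\nu=\nu_0$ is a $K$-invariant probability measure. The set of $g$ such that $\nu\ll g\nu$ has full Haar measure by the above, and is stable under products, hence equals $G$. Thus, all the $\nu_w$ are equivalent. Consequently, $f(0)\ne0$ for $m_0$-almost every $f$, and
\begin{equation}\label{eq:RN}
\frac{\mathrm d(g\nu)}{\mathrm d\nu}(f)=\ee^{p(u_f(g0)-u_f(0))}.
\end{equation}

\textsc{Step III.} Let $E\subseteq Y'$ be invariant up to null sets, with $\nu(E)>0$, and let $\nu_E$ be the normalized restriction of $\nu$ to $E$. Then, $\nu_E$ also satisfies~\eqref{eq:RN}. The computation leading to~\eqref{eq:upper}, with $\epsilon=q=p$ and $\chi(x)=px$, only involves the differences $u_f(0)-u_f(kg0)$, which are well defined on $Y'$. It gives
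\[
\Ent(g\nu_E|\nu_E)\leq p\lambda_+\ell(g)+1 .
\]
By Theorem~\ref{teo:entropy}, some finite invariant measure is not singular with respect to $\nu_E$. Its $\nu_E$-absolutely continuous part is non-zero, and is invariant because $\nu_E$ is quasi-invariant. By the arbitrariness of $E$ and exhaustion, there is an invariant probability measure $m_1$ on $Y'$ which is equivalent to $\nu$.

For almost every $y\in Y'$, let $F(y)\in Y$ be the representative of $y$ such that $|F(y)(0)|^p=(\mathrm d\nu/\mathrm dm_1)(y)$. By~\eqref{eq:RN},
\[
\frac{\mathrm d\nu_w}{\mathrm dm_1}(y)=\ee^{pu_{F(y)}(w)}.
\]
Fix $g\in G$. Since $g\nu_w=\nu_{gw}$ and $gm_1=m_1$, for almost every $y$ we have $u_{F(gy)}(gw)=u_{F(y)}(w)$ for all $w$ in a countable dense set. In other words, $F(gy)=U_\lambda(g)F(y)$ in $Y$. Hence the image $m$ of $m_1$ under $F$ is an invariant probability measure. The right-hand side of~\eqref{eq:rep} equals $\int|\sum_j\overline{c_j}f(w_j)/f(0)|^p\dd\nu$ for both $m_0$ and $m$, so that $m$ satisfies~\eqref{eq:rep}. In particular, $m$ satisfies~\eqref{eq:log}. This proves (2), and (1) follows from Theorem~\ref{teo:wallach}.

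\textsc{Step IV.} In both cases of (3) we have $\lambda<d/r$. Let $m=\int m_x\dd x$ be the ergodic decomposition of $m$, and set $B=\int c_{m_x}^{p/2}\dd x>0$. For $\phi=\sum_jc_j\Kc_{w_j}$, formula~\eqref{eq:covariance} gives
\[
\int\Big|\sum_j\overline{c_j}f(w_j)\Big|^2\dd m_x(f)=c_{m_x}\|\phi\|_{\Ac_\lambda}^2 .
\]
By H\"older's inequality and~\eqref{eq:rep}, $\|\phi\|_X^p\geq B\|\phi\|_{\Ac_\lambda}^p$ if $p>2$, and $\|\phi\|_X^p\leq B\|\phi\|_{\Ac_\lambda}^p$ if $p<2$. In the latter case, Theorem~\ref{teo:moments} with $q=2$ gives $B\leq C^p\int|f(0)|^p\dd m<\infty$.
\end{proof}

\section{Invariant Random Divisors}\label{sec:6}

We identify an effective divisor in $D$ with its current of integration. We set $dd^c=\frac i\pi\partial\overline\partial$ and $\omega=-\frac12dd^c\log h(z,z)$. Then, $\omega$ is an invariant K\"ahler form, and the Poincar\'e--Lelong formula reads
\begin{equation}\label{eq:PL}
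dd^cu_f=\Div f-\lambda\omega .
\end{equation}

\begin{deff}
An \emph{invariant random divisor} is a random effective divisor $Z$ whose law is $G$-invariant and whose mass on every compact set has a finite second moment. The current $\mathbb E Z$ is then invariant, hence equal to $\lambda\omega$ for some $\lambda\geq0$. We call $\lambda$ the \emph{intensity} of $Z$.
\end{deff}

\begin{teo}\label{teo:div}
Take $\lambda\geq0$. If $\lambda\in\Wc$, then there is an ergodic invariant random divisor with intensity $\lambda$.

Conversely, assume that $r\geq3$, and let $Z$ be an ergodic invariant random divisor with intensity $\lambda$. Then, $\lambda\in\Wc$, and $Z=\Div f$ for a random function $f$ whose law is $\lambda$-invariant.
\end{teo}

The converse fails on the Lie balls, which have rank $2$. Indeed, a Poisson process of totally geodesic complex hypersurfaces may have any intensity. The proof below adapts the Hodge-theoretic argument which is familiar for compact quotients of $D$, and then appeals to Theorem~\ref{teo:wallach}.

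\begin{proof}
For the law of Example~\ref{ex:gauss}, $u_f(0)$ is square-integrable. The same then holds for almost every ergodic component of this law. For such a component, testing~\eqref{eq:PL} against smooth compactly supported forms shows that $\Div f$ is an invariant random divisor. Its intensity is $\lambda$, since $\mathbb E\,u_f(z)$ is constant. We now prove the converse.

\textsc{Step I.} Let $L^2_0$ be the space of square-integrable functions of $Z$ with mean zero. By ergodicity, $G$ has no non-zero invariant vectors in $L^2_0$. Let $T$ be an integral operator on $D$ whose kernel, with respect to the invariant volume, is smooth, $G$-invariant, supported in $\{\dist\leq1\}$, and such that $T1=1$. Then, $T$ commutes with $G$ and fixes the pluriharmonic functions.

Since $D$ is convex, each $Z$ is the divisor of some $f_Z\in\Hol(D)$, and $u_{f_Z}$ is determined up to a pluriharmonic function. The smooth closed real $(1,1)$-form
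\[
\alpha_Z=dd^c(Tu_{f_Z})
\]
therefore depends only on $Z$, and does so equivariantly. To compute it on a compact set, we may replace $u_{f_Z}$ by any potential of $Z-\lambda\omega$ on $\rho D$, for $\rho<1$ close to $1$. The usual integral solution operators for $d$ and $\overline\partial$ on convex domains provide such a potential. It depends linearly on $Z-\lambda\omega$, and its $L^1$ norm is bounded by a constant times the mass of this current on a larger compact set. Hence the coefficients of $\alpha_Z$ have mean zero, and their derivatives of every order are locally dominated by square-integrable functions of $Z$. In particular, the coefficients of $\alpha_Z(0)$ are smooth vectors of $L_0^2$.

\textsc{Step II.} Identify a $K$-fixed vector $\phi\in L^2_0$ with the equivariant random function $\phi_Z\colon g0\mapsto\phi(g^{-1}Z)$ on $D$. The Casimir operator $\mathcal C$ then acts as the Laplace--Beltrami operator, and $-\langle\mathcal C\phi|\phi\rangle=\sum_i\|X_i\phi\|^2$ for an orthonormal basis $(X_i)$ of $\mathfrak p$. By Proposition~\ref{prop:Oh}, $K$-fixed unit vectors of $L_0^2$ cannot be almost invariant. Hence the self-adjoint operator $\mathcal C$ has a bounded inverse on the $K$-fixed vectors. This inverse preserves smoothness, by ellipticity. Apply it to the trace of $\alpha_Z(0)$ with respect to $\omega$. We obtain a real $K$-fixed smooth vector $\phi$ such that
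\[
\alpha'_Z=\alpha_Z-dd^c\phi_Z
\]
is almost surely trace-free.

A closed trace-free $(1,1)$-form is harmonic, by the K\"ahler identities. By Kuga's lemma (cf.~\cite[II.2]{BW}), the Hodge Laplacian acts on the coefficients of $\alpha'_Z(0)$ as $-\mathcal C$. Thus, $\alpha'_Z(0)$ defines a $K$-equivariant linear mapping of $\Lambda^2\mathfrak p$ into the subrepresentation $\ker\mathcal C$ of $L^2_0$. This subrepresentation is a direct integral of non-trivial irreducible representations on which $\mathcal C$ vanishes. Since $r\geq3$, Proposition~\ref{prop:BW} shows that $\alpha'_Z=0$ almost surely.

\textsc{Step III.} It follows that $\phi_Z-Tu_{f_Z}$ is pluriharmonic, hence equal to the real part of some $\psi\in\Hol(D)$. The function $F_Z=\ee^\psi f_Z$ satisfies
\[
\Div F_Z=Z\qquad\text{and}\qquad Tu_{F_Z}=\phi_Z .
\]
The Borel mapping $f\mapsto(\Div f,Tu_f)$ is one-to-one on $Y$ and equivariant. Therefore, $Z\mapsto F_Z\in Y$ is measurable and equivariant almost everywhere. Its distribution is a $\lambda$-invariant law, and $\lambda\in\Wc$ by Theorem~\ref{teo:wallach}.
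\end{proof}

\begin{cor}
Assume that $r\geq3$, and let $Z$ be an ergodic invariant random divisor with intensity $\lambda$. Then, almost surely, $Z$ has at most $2\lambda/a$ irreducible components, counted with multiplicity.
\end{cor}

\begin{proof}
By ergodicity, the number $N\in\{0,1,\dots,\infty\}$ of components is almost surely constant. Take $\theta\in(0,1)$, and keep each component independently with probability $\theta$. The result is an invariant random divisor with intensity $\theta\lambda$, which is non-empty with probability $1-(1-\theta)^N$. By Theorem~\ref{teo:div}, almost all its non-empty ergodic components have intensity at least $a/2$. Hence
\[
\theta\lambda\geq\frac a2\big(1-(1-\theta)^N\big).
\]
Dividing by $\theta$ and letting $\theta\to0$, we get $\lambda\geq Na/2$.
\end{proof}

\end{document}
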